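\documentclass[10pt,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{expl}[thm]{Example}

\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bC}{\mathbb C}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bG}{\mathbb G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cV}{\mathcal V}
\newcommand{\fF}{\mathfrak F}
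\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fa}{\mathfrak a}
\newcommand{\bn}{\mathbf n}
\newcommand{\bw}{\mathbf w}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rk}{rk}

\title{Rigidity of birational loops and the classification\\ of dense finite translation orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine when a group generated by fibrewise translations of finitely many abelian fibrations on a complex variety has a Zariski-dense set of finite orbits. Each translation is assumed to generate its generic fibre. No condition is placed on the number, dimensions, mutual position or variation of the fibrations. Density forces the variety to be covered, generically finitely and equivariantly, by an abelian scheme with an affine action. If there is no invariant rational function, the variety is birational to a finite quotient of an abelian variety. For full group orbits, this removes the dominance and non-isotriviality hypotheses from a theorem of Dolce and Tropeano. The main new tool is a rigidity theorem for families of birational maps whose torsion members preserve finite sets.
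\end{abstract}

\tableofcontents

\section{Introduction}

A single automorphism often has a dense set of periodic points. A large group, by contrast, is expected to have few finite orbits unless it comes from affine maps of a torus. Cantat and Dujardin \cite{CD} confirmed this for groups of automorphisms of projective surfaces that are defined over a number field and contain parabolic and loxodromic elements.

Translations along the fibres of an abelian fibration give a natural class of groups in every dimension. Corvaja, Tsimerman and Zannier \cite{CTZ} treated surfaces with two non-isotrivial elliptic fibrations. Dolce and Tropeano \cite{DT} considered two fibrations $f_1,f_2$ of a complex variety of any dimension, under two hypotheses: (H1) the map $(f_1,f_2)$ is dominant, and (H2) each translation generates its generic fibre. They proved that finite orbits are not Zariski dense if the first fibration is non-isotrivial. They also showed by examples that isotrivial fibrations can behave in either way.

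Here we give a necessary and sufficient condition for density. We allow any number of fibrations, isotrivial or not, and we drop (H1).

The difficulty is visible on $E\times E\times F$, where $E$ is an elliptic curve and $F$ is any variety. The two standard shears of $E\times E$ lift to fibrewise translations in many ways, twisted by birational maps of $F$ (Example~\ref{ex:skew}). Every point above a torsion point of $E\times E$ satisfies all the torsion conditions that a finite orbit imposes, so relative Manin--Mumford gives no obstruction. One has to study the birational maps of $F$ obtained by moving along closed paths in $E\times E$. These may generate an infinite-dimensional group.

\subsection{Main results on translation orbits}

A \emph{translation system} is a complex projective variety $X$ with the following data for $i=1,\dots,r$: a dense open subset $\cA_i\subseteq X$, a morphism $f_i\colon\cA_i\to S_i$ to a smooth variety which is a torsor under an abelian scheme $\cB_i/S_i$, and a section $\sigma_i\in\cB_i(S_i)$. Put
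\[
t_i(p):=p+\sigma_i(f_i(p)),\qquad \Gamma:=\langle t_1,\dots,t_r\rangle\subseteq\Bir(X),\qquad X^\circ:=\bigcap_i\cA_i .
\]
As in \cite{DT}, the letter $t_i^{\pm1}$ is evaluated only on $\cA_i$, the orbit $\Gamma(p)$ consists of the values at $p$ of all words that can be evaluated there, and $\fF(\Gamma)$ is the set of points with finite orbit. We keep the name of the generation hypothesis:
\begin{enumerate}
\item[(H2)] $\bZ\sigma_i$ is Zariski dense in $\cB_i$ for every $i$.
\end{enumerate}
It can always be arranged by replacing each $t_i$ by a power and refining $f_i$.

The system is \emph{of Kummer type} if there are an abelian scheme $\cJ/Y$, abelian subschemes $\cJ_i$ with sum $\cJ$, $\cJ_i$-invariant $Y$-morphisms $\tilde\sigma_i\colon\cJ\to\cJ_i$, and a dominant, generically finite map $q\colon\cJ\dashrightarrow X$ which sends general cosets of $\cJ_i$ onto fibres of $f_i$ and satisfies
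\[
q\bigl(x+\tilde\sigma_i(x)\bigr)=t_i(q(x)).
\]
Let $\xi:=(f_i^*\sigma_i)_i$, a section of $\prod_if_i^*\cB_i$ over $X^\circ$. Let $\beta_\xi$ be its Betti map and $d_\xi$ the relative dimension of the Zariski closure of $\bZ\xi$.

\begin{mainthm}\label{thm:A}
For a translation system satisfying \textup{(H2)}, the following are equivalent:
\begin{enumerate}
\item[$(i)$] $\fF(\Gamma)$ is Zariski dense in $X$;
\item[$(ii)$] the system is of Kummer type and $\rk\beta_\xi=2d_\xi$.
\end{enumerate}
\end{mainthm}

The rank condition says only that the $t_i$ have a dense set of common periodic points. The base $Y$ accounts for the invariant rational functions. Under (H1) and (H2) there are none, since they lie in $\bC(S_1)\cap\bC(S_2)$. The next statement therefore covers all the double families of \cite[Theorem~C]{DT}, and settles the isotrivial case left open there.

\begin{mainthm}\label{thm:B}
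Assume \textup{(H2)} and $\bC(X)^\Gamma=\bC$. Then $\fF(\Gamma)$ is Zariski dense if and only if $X$ is birational to the quotient of an abelian variety $J$ by a finite group, in such a way that the $t_i$ lift to affine automorphisms of $J$ generating a group with a finite orbit.
\end{mainthm}

Because Theorem~\ref{thm:A} assumes nothing about the position of the fibrations, it can be applied to subvarieties. It then describes the exceptional locus as well.

\begin{mainthm}\label{thm:C}
Consider an arbitrary translation system.
\begin{enumerate}
\item[$(i)$] Let $Z$ be an irreducible component of the Zariski closure of $\fF(\Gamma)\cap X^\circ$. For some $m\geq1$, the maps $t_i^m$ preserve $Z$ and induce on it a translation system of Kummer type.
\item[$(ii)$] If \textup{(H2)} holds and the system is not of Kummer type, there are proper closed subsets $Z_i\subsetneq S_i$ with $\fF(\Gamma)\cap\cA_i\subseteq f_i^{-1}(Z_i)$ for all $i$.
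\end{enumerate}
\end{mainthm}

Fibres of dimension zero are allowed in $(i)$, so $Z$ may be fixed pointwise by the $t_i^m$.

\subsection{Rigidity of loops}

If finite orbits are dense, then on a finite cover the fibres of $f_i$ become the orbits of birational actions of abelian schemes. Theorem~\ref{thm:A} amounts to saying that these actions commute. The words with total displacement zero form a family of birational maps $g_w$, parametrized by an abelian scheme. We call it a \emph{loop family}. Finite orbits make it \emph{periodic}: many of its torsion members almost preserve a finite set in general position. Both terms are made precise in Definition~\ref{def:loop}.

\begin{mainthm}\label{thm:D}
No loop family is periodic.
\end{mainthm}

If the $g_w$ generate an algebraic group, we use the strong Tits alternative and uniform Manin--Mumford. Otherwise we look at the average height of the finite sets. If it is bounded, iterated commutators move points too little to be compatible with Liouville's inequality. If it is unbounded, a normalized limit gives an invariant linear form on divisors. A residue argument then removes the part of the parameter space that varies in moduli, and a slope inequality shows that the group is algebraic after all.

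\subsection{Comparison with earlier work}

The reduction in Subsection~\ref{ss:split} is the method of \cite{DT}, relative Manin--Mumford followed by isogeny rigidity, applied to all words at once. The papers \cite{CTZ,DT} also treat the ordered words $t_1^nt_2^m$. Our results concern the full group, and Example~\ref{ex:skew} shows that they fail for ordered words.

Several ideas in the proof of Theorem~\ref{thm:D} are borrowed. Heights are averaged over finite orbits in \cite{CD}. The commutator technique is due to Ghys \cite{Ghys}; Rebelo and Reis \cite{RR} relate finite orbits to solvability for groups of germs. Our limit height is a globally valued field in the sense of \cite{BDHS}, and the link between such fields and the gap principle is explained by Hultberg \cite{Hu}, following Hrushovski. Proposition~\ref{prop:transfer} adapts the variational argument of Szpiro--Ullmo--Zhang \cite{SUZ} and Yuan \cite{Yuan}. We also use an averaging argument of Hindry and Silverman \cite{HS} and Bost's slope method \cite{Bost}.

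\paragraph{Organization of the paper.}
Section~\ref{s:not} fixes notation and states the main quoted results. Section~\ref{s:loops} proves Theorem~\ref{thm:D} without reference to translation systems. In Section~\ref{s:orbits} we construct periodic loop families from finite orbits, deduce Theorems~\ref{thm:A}--\ref{thm:C}, and give two examples.

\section{Notation and conventions}\label{s:not}

\begin{itemize}
\item[$(1)$] Varieties are irreducible and quasi-projective. A sequence of points is \emph{generic} if each proper closed subset contains only finitely many of its terms. On a $\Qb$-variety we fix a projective embedding, write $h$ for the Weil height, and put $h^+:=h+1$. A morphism multiplies $h^+$ by at most a constant. A torsion point $w$ of an abelian scheme, lying above $\tau$, satisfies $h^+(w)\ll h^+(\tau)$ by the Silverman--Tate estimate \cite{Si}.

\item[$(2)$] Let $Z\to T$ have geometrically irreducible generic fibre, and let $(\tau_\nu)$ be generic in $T$. Finitely supported probability measures $\lambda_\nu$ on $Z_{\tau_\nu}$ are \emph{diffuse} if, for each $d$, we have $\lambda_\nu(V)\to0$ uniformly over hypersurfaces $V\not\supseteq Z_{\tau_\nu}$ of degree at most $d$. This property passes to products, to images under fibrewise dominant maps, and to lifts under isogenies.

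Suppose that sets $\Omega_\nu\subseteq Z_{\tau_\nu}$ lie in no such $V$, for each $d$ and all large $\nu$. Then they carry diffuse measures. Indeed, let $N_d$ be the dimension of the space of forms of degree $d$ on $Z_{\tau_\nu}$. For large $\nu$, choose $dN_d$ points of $\Omega_\nu$ successively, any $N_d$ of which impose independent conditions on these forms. Each choice has to avoid boundedly many hypersurfaces. Then let $d$ grow slowly with $\nu$.

\item[$(3)$] A \emph{divisor} on a $\Qb$-variety is an $\mathbb R$-Cartier divisor on some projective birational model, identified with its pullbacks. The maximum of two $\bQ$-divisors exists on a higher model. We write $D^+:=\max(D,0)$, $\log|\varphi|:=-\operatorname{div}\varphi$ and $\log^+|\varphi|:=(\log|\varphi|)^+$.

An abelian variety $B$ over a function field extends, after a finite extension, to a semiabelian scheme over a projective model. The bundles $\Lie B$ and $\omega_B:=\det(\Lie B)^\vee$ are taken there. They are invariant under isogeny, and a power of $\omega_B$ is the pullback of an ample bundle on the minimal compactification of the moduli space \cite{FC}.

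\item[$(4)$] We use the following results, all in characteristic zero.
\begin{itemize}
\item[(R1)] \emph{Relative Manin--Mumford} \cite[Theorems~1.1 and~1.3]{GH}. Let $Z$ be a subvariety of an abelian scheme of relative dimension $b$, with $\bZ Z$ Zariski dense. Torsion points are Zariski dense in $Z$ if and only if $Z$ has Betti rank $2b$. In that case $\dim Z\geq b$.

\item[(R2)] \emph{Isogeny rigidity} \cite[Corollary~3.10]{DT}. Let $A$ be a complex abelian variety and let $a\in A$ generate a Zariski-dense subgroup. An abelian variety over $\bC(A)$ which is $\bC(A)$-isogenous to its pullback under translation by $a$ is isotrivial.

\item[(R3)] \emph{Gap principle} \cite[Theorem~1.2]{GGK}. Let $D$ be a subvariety of a polarized abelian variety $A/\Qb$ such that $D-D$ generates $A$. Let $D^\circ$ be the complement of the positive-dimensional cosets contained in $D$. The points of $D^\circ$ with $\hat h\leq c_1\max(1,h_{\rm Fal}(A))$ lie in a proper closed subset of $D$ of degree less than $c_2$. Here $c_1,c_2>0$ depend only on $\dim A$ and $\deg D$.

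\item[(R4)] \emph{Uniform Manin--Mumford} \cite[Theorem~1.1]{HLY}. Let $A$ be a polarized abelian variety. The torsion points of a subvariety $Z\subseteq A\times\bG_m$ lie in a union of cosets contained in $Z$, whose number is bounded in terms of $\dim A$ and $\deg Z$.

\item[(R5)] \emph{Strong Tits alternative} \cite{Br}. If a finite subset of $\mathrm{GL}_d(\bC)$ generates a group which is not virtually solvable, then two words in it, of length bounded in terms of $d$, generate a free group of rank two.

\item[(R6)] \emph{Commutator lemma} \cite[\S2]{Ghys}. Let $\Sigma_0$ be a finite set of holomorphic embeddings of the unit ball of $\bC^n$ in $\bC^n$, within a sufficiently small distance $\epsilon$ of the identity. Let $\Sigma_{j+1}$ consist of the commutators of elements of $\Sigma_j$. The elements of $\Sigma_j$ are defined on the ball of radius $1/2$, and are within $2^{-j}\epsilon$ of the identity there.
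\end{itemize}
\end{itemize}

\section{Heights of finite sets and rigidity of loop families}\label{s:loops}

In this section the ground field is $\Qb$.

\subsection{Loop families}

Let $X\to T$ be a dominant morphism of smooth varieties, and let $k$ be an algebraic closure of $\Qb(T)$. Assume that $F:=X_k$ is irreducible of dimension $n\geq1$. Let $W/T$ be an abelian scheme; we also write $W$ for $W_k$.

\begin{defn}\label{def:loop}
A \emph{loop family} is a birational self-map $g\colon(w,x)\mapsto(w,g_wx)$ of $W\times_TX$, defined at the generic point of $0\times X$, such that:
\begin{itemize}
\item[(L1)] $W$ is the sum of abelian subvarieties along which $g_w$ is the identity;
\item[(L2)] the map $W\times F\dashrightarrow F\times F$, $(w,x)\mapsto(x,g_wx)$, is dominant.
\end{itemize}
It is \emph{periodic} if, for every dense open $X_1\subseteq X$, there are a generic sequence $(\tau_\nu)$ in $T$, diffuse measures $\lambda_\nu$ supported on torsion points of $W_{\tau_\nu}$, and nonempty finite sets $O_\nu\subseteq(X_1)_{\tau_\nu}$ such that
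\begin{equation}\label{eq:per}
\min_{x\in O_\nu}\lambda_\nu\{w: g_wx\text{ and }g_w^{-1}x\text{ are defined and lie in }O_\nu\}\longrightarrow1 .
\end{equation}
\end{defn}

Three operations preserve periodic loop families. The first is generically finite base change. The second replaces $g$ by the family $g^{(M)}_{\bw}:=g_{w_1}\cdots g_{w_M}$ over $W^M$; here one takes product measures. The third is passage to a \emph{quotient}. By this we mean a family $(X'/T',W',g')$ with $\dim X'>\dim T'$ that is induced from $g$ by dominant maps $T\dashrightarrow T'$ and $X\dashrightarrow X'\times_{T'}T$ and a surjection $W\to W'_k$. Here one takes the images of $\tau_\nu$, $\lambda_\nu$ and $O_\nu$; regularity of $g'$ along $0\times X'$ follows by flat descent.

\begin{lem}\label{lem:orbit}
Let $(g_w)$ be an irreducible family of birational self-maps of a variety $F$, containing the identity and with no nonconstant invariant rational function. Then $g^{(M)}$ satisfies \textup{(L2)} for large $M$.
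\end{lem}

\begin{proof}
The closures of the images of $(\bw,x)\mapsto(x,g^{(M)}_\bw x)$ are irreducible and increase with $M$. They are therefore eventually equal to some $Z\subseteq F\times F$, which is stable under a general $g_w$ acting on either factor. The Chow point of the fibre $Z_x$ is then an invariant function of $x$, hence constant. Since $x\in Z_x$, we get $Z_x=F$.
\end{proof}

\emph{For the rest of this section we assume that a periodic loop family exists, and we fix one with $\dim X$ minimal.}

Let $W^\circ\ni0$ be the open set of $w$ such that $g$ is a local isomorphism at the generic point of $w\times F$. Let $\Lambda\subseteq\Bir(F)$ be generated by the $g_w$ with $w\in W^\circ(k)$. An invariant vector field $\partial\in\Lie W^M$ gives a \emph{velocity field} $\eta_\partial$ on $F$, defined over $k(W^M)$. For a rational function $\varphi$, which may depend on the parameters,
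\begin{equation}\label{eq:eta}
\eta_\partial\varphi=\bigl(\partial(\varphi\circ g^{(M)})\bigr)\circ(g^{(M)})^{-1}-\partial\varphi .
\end{equation}
Let $e_M$ be the dimension of the $k(W^M)$-span of these fields. It is the dimension of the image of $g^{(M)}$ in $\Bir(F)$. Finally, fix generators $\varphi_1,\dots,\varphi_N$ of the field $\Qb(X)$.

\subsection{The case of an algebraic group}

\begin{prop}\label{prop:alg}
The sequence $(e_M)$ is unbounded.
\end{prop}

\begin{proof}
Otherwise the closures of the images of the $g^{(M)}$ stabilize to a closed connected subgroup $G$ of $\Bir(F)$ of finite dimension. Such a subgroup is algebraic \cite{RUvS}. After replacing $W$ by a power, $g\colon W\dashrightarrow G$ is dominant. By Weil's regularization theorem and (L2), we may assume that $F$ is an open subset of a homogeneous space of $G$.

Let $\alpha$ be the Albanese map of $F$. Then $\alpha(g_wx)-\alpha(x)$ is a homomorphism in $w$, which vanishes by (L1). So $\alpha$ is constant by (L2). By the Nishi--Matsumura theorem \cite{Ma}, the largest abelian quotient of $G$ maps to the Albanese variety with finite kernel. Hence $G$ is linear.

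Spread $G$ and its action out over a cover of $T$, and take data as in \eqref{eq:per}. For large $m$, a general point of $F^m$ has trivial stabilizer. By (L2), \eqref{eq:per} and diffuseness, $O_\nu$ lies in no hypersurface of bounded degree for large $\nu$, provided $X_1$ is small enough. So there is $\mathbf x_\nu\in O_\nu^m$ with trivial stabilizer. The set
\[
E_\nu:=\{e\in G_{\tau_\nu}:e\mathbf x_\nu\in O_\nu^m\}
\]
is finite and nonempty. Uniformly in $e\in E_\nu$, we have $g_w^{\pm1}e\in E_\nu$ with probability $1-o(1)$.

Suppose that $G\subseteq\mathrm{GL}_d$ is not solvable. A virtually solvable subgroup of $\mathrm{GL}_d(\bC)$ has a solvable subgroup of bounded index and bounded derived length, by the theorems of Mal'cev--Platonov and Zassenhaus. So all these groups satisfy one nontrivial law in two variables. The group $G$ contains a free group and does not satisfy it. By diffuseness and Markov's inequality, we can choose $w,w'$ such that $g_w,g_{w'}$ violate the law and each moves only $o(|E_\nu|)$ points out of $E_\nu$. By (R5), two free generators of a free subgroup also move only $o(|E_\nu|)$ points out of $E_\nu$. This subgroup acts freely on $G_{\tau_\nu}$, so we contradict the non-amenability of the free group.

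Hence $G$ is solvable. It has a surjective character $\chi\colon G\to\bG$, with $\bG=\bG_a$ or $\bG_m$. Choose a total group order on $\bG(\Qb)$ modulo torsion, and take $e\in E_\nu$ with $\chi(e)$ maximal. If $g_w^{\pm1}e\in E_\nu$, then $\chi(g_w)$ is torsion. Thus the nonconstant function $\chi\circ g$ takes torsion values with probability $1-o(1)$. For $\bG_a$ this contradicts diffuseness. For $\bG_m$, apply (R4) to the closure of its graph in $W_{\tau_\nu}\times\bG_m$. A coset in that closure either has constant second coordinate, or projects into the indeterminacy locus. So $\chi\circ g$ takes boundedly many values with probability $1-o(1)$, which again contradicts diffuseness.
\end{proof}

\subsection{Vector fields and distribution of the finite sets}

Let $\fg$ be the Lie algebra of rational vector fields on $F$ generated over $k$ by the $\Lambda$-conjugates of the velocity fields at points of $W^\circ(k)$. Since $\dim\fg\geq e_M$ for all $M$, it is infinite-dimensional.

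\begin{lem}\label{lem:lie}
The following assertions hold.
\begin{itemize}
\item[$(i)$] A $\Lambda$-stable subfield of $k(F)/k$ which is algebraically closed in $k(F)$ equals $k$ or $k(F)$.
\item[$(ii)$] No nonzero vector field commutes with a nonzero $\Lambda$-stable space of vector fields.
\item[$(iii)$] $\Lambda$ has no nonconstant invariant function on $F\times F$.
\item[$(iv)$] There is a finite-dimensional subspace $V_0\subseteq\fg$ such that all the spaces $V_{j+1}:=[V_j,V_j]$ are nonzero.
\end{itemize}
\end{lem}

\begin{proof}
$(i)$ Any other such field gives, after a finite base change, a quotient of smaller dimension.

$(ii)$ Let $\fa\neq0$ be $\Lambda$-stable. By $(i)$, the functions killed by $\fa$ are constant. The coefficients of a normalized minimal $k(F)$-linear relation among fields commuting with $\fa$ are killed by $\fa$. So the centralizer of $\fa$ has dimension at most $n$ over $k$. If $\fa$ were finite-dimensional, differentiation would give $[\fg,\fa]\subseteq\fa$, and its centralizer would contain a subspace of finite codimension in $\fg$. Thus every nonzero $\Lambda$-stable space is infinite-dimensional. The centralizer of $\fa$ is $\Lambda$-stable, so it is zero.

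$(iii)$ Let $\psi(x,y)$ be invariant and nonconstant. By (L2) it depends on $x$. Consider the algebraic closure in $k(F)$ of the field generated by the $\psi(\cdot,y)$, for $y$ in a sufficiently small dense open set. It is $\Lambda$-stable, hence equal to $k(F)$. So $\psi(\cdot,y_1),\dots,\psi(\cdot,y_n)$ are algebraically independent for general $y_1,\dots,y_n$. A field in $\fg$ vanishing at all the $y_i$ kills these functions, and is zero. Hence every finite-dimensional subspace of $\fg$ has dimension at most $n^2$, a contradiction.

$(iv)$ Suppose that $V_j$ is eventually zero for every $V_0$. This property passes to subalgebras, quotients and scalar extensions. We claim that in a Lie algebra $\fg$ with this property, over an algebraically closed field, a subalgebra $\fh$ of codimension $d$ contains the derived algebra $\fg^{(2d)}$.

The image of $\fh$ in $\mathfrak{gl}(\fg/\fh)$ is solvable. By Lie's theorem, $\fh$ has codimension one in a larger subalgebra. By induction it is enough to treat $d=1$. In that case the formal action on $\fg/\fh$ is a homomorphism from $\fg$ to the formal vector fields in one variable, with kernel contained in $\fh$. Three such fields of orders $a<b<c$ have brackets of distinct orders $a+b-1$, $a+c-1$, $b+c-1$, and this can be repeated indefinitely. So the image has dimension at most two, and $\fg^{(2)}\subseteq\fh$.

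Extend scalars and apply the claim to the fields vanishing at the generic point of $F$. We obtain $\fg^{(2n)}=0$. The last nonzero derived algebra is then abelian and $\Lambda$-stable, contrary to $(ii)$.
\end{proof}

By $(iii)$ and Lemma~\ref{lem:orbit}, we may replace $W$ by a power and assume that, for generic $(w,x,y)$,
\begin{equation}\label{eq:two}
\Lie W\longrightarrow T_xF\oplus T_yF,\qquad \partial\longmapsto(\eta_\partial(x),\eta_\partial(y)),\quad\text{is surjective.}
\end{equation}
Let $U\subseteq W\times_TX$ be the largest open set on which $g$ is an open immersion. Choose $X_1$ so that, for every $x\in X_1$, we have $(0,x)\in U$, the fibre through $x$ is irreducible, and both maps $w\mapsto g_w^{\pm1}x$ dominate that fibre. Fix $\tau_\nu,\lambda_\nu,O_\nu$ for this $X_1$. By diffuseness, \eqref{eq:per} still holds if we evaluate $g$ only on $U$ and $g^{-1}$ only on $g(U)$. Let $\mu_\nu$ be the uniform probability measure on $O_\nu$, and put
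\[
H_\nu:=\int h^+\,d\mu_\nu .
\]

\begin{lem}\label{lem:weights}
The measures $\mu_\nu$ and $H_\nu^{-1}h^+\mu_\nu$ are diffuse.
\end{lem}

\begin{proof}
Let $\rho$ be $1$ or $h^+$. If $(w,x)\in U$ and $w$ is torsion, then $\rho(x)\leq c\,\rho(g_wx)$ by convention $(1)$. For a hypersurface $V$ of bounded degree not containing the fibre, \eqref{eq:per} gives
\[
(1-o(1))\sum_{x\in O_\nu\cap V}\rho(x)\leq c\sum_{x'\in O_\nu}\rho(x')\,\lambda_\nu\{w:g_w^{-1}x'\in V\}.
\]
The last set of parameters lies in a hypersurface of bounded degree in $W_{\tau_\nu}$. Its measure therefore tends to zero, uniformly in $x'$ and $V$.
\end{proof}

\subsection{Bounded height}

\begin{prop}\label{prop:bounded}
We have $H_\nu\to\infty$.
\end{prop}

\begin{proof}
Suppose that $H_\nu$ is bounded along a subsequence. Enlarge the space $V_0$ of Lemma~\ref{lem:lie} so that it is spanned by iterated brackets $\zeta_1,\dots,\zeta_s$ of the generators of $\fg$. Brackets are leading terms of commutators. Hence there are words $\gamma_i(\bw)$ in the maps $g_{w_j}^{\pm1}$, with $\bw\in W^M$, and a formal arc $\bw(\epsilon)$ in $(W^\circ)^M$, such that
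\[
\gamma_i(\bw(\epsilon))=\mathrm{id}+\epsilon^{a_i}\zeta_i+O(\epsilon^{a_i+1}),\qquad a_i\geq1 .
\]
Put $\alpha_i:=\gamma_i(\bw)^{-1}\gamma_i(\bw')$. Specializing $(\bw,\bw')$ to $(\bw(0),\bw(\epsilon))$ and using $V_j\ne0$, we see that some $j$-fold iterated commutator $\delta_j$ of the $\alpha_i$, formed as in (R6), is not identically trivial. So $\psi_j:=\varphi_l\circ\delta_j-\varphi_l$ is a nonzero function on $W^{2M}\times_TX$ for some $l=l(j)$.

Outside a set of $\lambda_\nu^{2M}\otimes\mu_\nu$-measure $o(1)$, the word $\delta_j$ can be evaluated inside $O_\nu$, and $\psi_j$ is defined and nonzero. On this good set $\delta_j$ is injective for each value of the parameters. Integrating over it gives
\begin{equation}\label{eq:liouville}
\int h(\psi_j)\leq c\int\bigl(h^+(x)+h^+(\delta_jx)\bigr)\leq2cH_\nu ,
\end{equation}
where $c$ does not depend on $j$.

Take a number field $k_1\subset\bC$ over which the family and the $\varphi_l$ are defined. Average $\lambda_\nu^M\otimes\mu_\nu$ over $\operatorname{Gal}(\Qb/k_1)$, and let $m$ be a weak limit of these averages on the complex points of a compactification of $W^M\times_TX$. Let $Z$ be a hypersurface defined over $k_1$. Its mass tends to zero by diffuseness. Off $Z$, the averages of $-\log\operatorname{dist}(\cdot,Z)$ are bounded, because the average height is. Hence $m(Z)=0$. So the support of $m$ contains a point $(\bw^0,x^0)$ at which $X\to T$ is smooth, the $\varphi_l$ are regular, and the $\gamma_i$ are local isomorphisms.

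Choose a small ball about $x^0$ in fibre coordinates. There is a neighbourhood $N_1$ of $\bw^0$ such that the $\alpha_i$ satisfy the hypothesis of (R6) on this ball whenever $\bw,\bw'\in N_1$. Thus $|\psi_j|\leq c'2^{-j}$ on $N_1\times_TN_1\times_TN_2$, for a neighbourhood $N_2$ of $x^0$ independent of $j$. Each conjugate of $\lambda_\nu^M\otimes\mu_\nu$ is a product measure. By Cauchy--Schwarz, the Galois-averaged mass of $N_1\times_TN_1\times_TN_2$ is therefore at least $m(N_1\times_TN_2)^2-o(1)$.

The height of a nonzero algebraic number $z$ is at least $[k_1:\bQ]^{-1}$ times the average of $\max(0,-\log|z'|)$ over its $k_1$-conjugates $z'$. So the left side of \eqref{eq:liouville} is at least $c''j$ for large $j$ and then large $\nu$, with $c''>0$ fixed. This is a contradiction.
\end{proof}

\subsection{The limit height}

Fix a nonprincipal ultrafilter; limits in $\nu$ are now taken along it. The sequence $(\tau_\nu)$ embeds $\Qb(T)$ in the ultrapower of $\Qb$. Extending this embedding to $k$ lifts $(\tau_\nu)$ compatibly to all finite covers of $T$. We regard a $k$-variety as a $\Qb$-variety by spreading it out over such a cover.

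Let $Z$ be $F^m$ with the measures $m_\nu=\mu_\nu^m$. Alternatively, let $Z=A\times F$ for an abelian variety $A/k$, and let $m_\nu$ be the product of $\mu_\nu$ with diffuse measures on torsion points of $A$. For a divisor $D$ on $Z$, put
\[
\ell(D):=\lim_\nu\frac1{H_\nu}\int h_D\,dm_\nu ,
\]
where the integral is over a small dense open set. By convention $(1)$, Lemma~\ref{lem:weights} and Proposition~\ref{prop:bounded}, the limit is finite and depends neither on the open set nor on the choice of $h_D$. The form $\ell$ is linear, vanishes on principal divisors and is nonnegative on effective divisors. It is therefore nonnegative on pseudo-effective classes. It extends to generically finite covers of $Z$ by lifting points.

An effective divisor is \emph{null} if $\ell$ vanishes on it. A function $\varphi$ has \emph{height zero} if $\log^+|\varphi|$ is null. Such functions form a relatively algebraically closed subfield. This subfield does not contain $k(F)$, because $\ell$ takes the value $1$ on the hyperplane class of $X$.

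Let $S$ be $F$ or $A\times F$. Let $B/k$ be an abelian variety of dimension $b\geq1$ with a symmetric ample class $L$, and give $B\times S$ a product measure. A \emph{general curve} is a smooth projective curve $C$ mapping to a projective model of $S$ and meeting a suitable fixed dense open set. For a divisor $D$ on $B\times S$, let $\ell_C(D)$ be the intersection number, over the function field of $C$, of $D$ with $b$ copies of the canonically metrized $L$, divided by $L^b$. If $D$ comes from $S$, then $\ell_C(D)=\deg_CD$.

\begin{prop}\label{prop:transfer}
The number $\ell(D)$ does not depend on the diffuse torsion measures chosen on $B$. If $\ell_C(D)\geq0$ for every general curve $C$, then $\ell(D)\geq0$.
\end{prop}

\begin{proof}
For divisors $D_0,\dots,D_b$ on $B\times S$, let $\langle D_0\cdots D_b\rangle$ be the pushforward of their intersection, computed on a model $\pi\colon\cB\to\bar S$ that is flat over a smooth projective model of $S$. This class is compatible with base change, and its degree on a general curve is the intersection number over that curve.

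We first prove a relative form of Siu's inequality. If $P,Q$ are nef and $P-Q$ is big on the generic fibre, with volume $\vol(P-Q)$ there, then
\begin{equation}\label{eq:siu}
(b+1)\vol(P-Q)\,\ell(P-Q)\geq\ell\langle P^{b+1}\rangle-(b+1)\,\ell\langle P^bQ\rangle .
\end{equation}
After an alteration of $\bar S$ and a modification of $\cB$, we may assume that $\pi$ is flat with reduced fibres \cite{AK}. By continuity and homogeneity, we may assume that $P,Q$ are very ample and that $Q$ is an effective divisor containing no component of a fibre. Then all the divisors $iQ$ are flat over $\bar S$.

Fix a large $m$. The sheaves $\cE_i:=\pi_*\cO(mP-iQ)$, $0\leq i\leq m$, are saturated in the vector bundle $\cE_0$. After base change to a blow-up of $\bar S$ they are subbundles. Each $\cE_i/\cE_{i+1}$ injects into $\pi_*\cO_Q(mP-iQ)$, and hence into the globally generated bundle $\mathcal G:=\pi_*\cO_Q(mP)$. Completing this map by global sections to a generic isomorphism gives $\ell(\det\cE_i/\cE_{i+1})\leq\ell(\det\mathcal G)$. By Riemann--Roch,
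\[
\ell(\det\cE_m)\geq\ell(\det\cE_0)-m\,\ell(\det\mathcal G)
=\frac{m^{b+1}}{(b+1)!}\Bigl(\ell\langle P^{b+1}\rangle-(b+1)\ell\langle P^bQ\rangle\Bigr)+O(m^b).
\]
Let $\rho$ be the rank of $\cE_m$. The determinant of evaluation at $\rho$ independent points is a nonzero section of $\cO(mP-mQ)^{\boxtimes\rho}\otimes(\det\cE_m)^{-1}$ on a model of $B^\rho\times S$. Applying $\ell$, formed with the product measure, gives $\rho m\,\ell(P-Q)\geq\ell(\det\cE_m)$. As $\rho\sim m^b\vol(P-Q)/b!$, we obtain \eqref{eq:siu}.

Extend $L$ to an ample $\bQ$-divisor $L_0$ on a model, and put $L_j:=4^{-j}[2^j]^*L_0$. These classes are nef. Tate's telescoping argument gives an effective ample divisor $H$ on $\bar S$ such that, for $j'\geq j$, the class $L_j-L_{j'}$ is represented by a divisor between $-4^{-j}H$ and $4^{-j}H$. In particular, the pairings of copies of $L_j$ with fixed divisors have bounded $\ell$. Since $[2^j]$ preserves torsion points, $\ell(L_j)=O(4^{-j})$.

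Write $D=D_1-D_2$ with $D_1,D_2$ ample, and apply \eqref{eq:siu} to $P=L_j+\epsilon D_1$ and $Q=\epsilon D_2$. Using $\ell\langle L_j^{b+1}\rangle\geq0$, we get
\[
\vol(L+\epsilon D)\bigl(\epsilon\,\ell(D)+O(4^{-j})\bigr)\geq\epsilon\,\ell\langle L_j^bD\rangle-O(\epsilon^2).
\]
Let $j\to\infty$, then $\epsilon\to0$, and do the same for $-D$. The result is
\[
\ell(D)=\lim_j\ell\langle L_j^bD\rangle/L^b .
\]
The right side involves only $S$, which proves the first assertion. Under the hypothesis of the second, $\langle L_j^bD\rangle+c4^{-j}H$ has nonnegative degree on all general curves, for some $c$ independent of $j$. It is pseudo-effective by \cite{BDPP}, and so $\ell(D)\geq0$.
\end{proof}

It follows that $\ell$ is well defined on every $A\times F$ and is compatible with surjective homomorphisms. Moreover, for a surjection $\phi\colon A\to W$,
\begin{equation}\label{eq:inv}
\ell\ \text{ is invariant under }\ (a,x)\longmapsto(a,g_{\phi(a)}x).
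\end{equation}
To see this, use Poincar\'e reducibility to choose diffuse torsion measures on $A$ that project to $\lambda_\nu$. By \eqref{eq:per}, the map is then a measure-preserving bijection between two sets on whose complements $h^+(x)$ has integral $o(H_\nu)$.

\begin{lem}\label{lem:three}
The following assertions hold.
\begin{itemize}
\item[$(i)$] Let $\partial\in\Lie A$, and let $R\geq0$ be a divisor on a cover of $T$ bounding the poles of $\partial$ as a section of the bundle $\Lie A$. Then $(\log|\partial\varphi|-2\log^+|\varphi|-R)^+$ is null for every $\varphi\in k(A\times F)$.

\item[$(ii)$] Let $\Delta$ be a null divisor on $A\times F$. Let $D$ be a geometric component of the divisor it induces on $A_{k(F)}$, and let $\bar A$ be the quotient of $A$ by the identity component of the stabilizer of $D$. If $\dim\bar A\geq2$, then $\ell(\omega_{\bar A})=0$.

\item[$(iii)$] Let $E/k$ be an elliptic curve, $z$ a local parameter at $P\in E(k)$, and $\Omega$ the divisor of $dz(P)$ as a rational section of $\omega_E$. Let $\Theta$ be a Cartier divisor on $S$. Let $\psi\in k(E\times S)$ have expansion $\kappa z^{-p}+\cdots$ at $P$, with $p\geq1$ and $\kappa\neq0$. If $(\log|\psi|-\Theta)^+$ is null, then so is $(\log|\kappa|+p\Omega-\Theta)^+$.
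\end{itemize}
\end{lem}

\begin{proof}
We prove inequalities on general curves $C$, with constants independent of $C$, and apply Proposition~\ref{prop:transfer}. We may pass to finite covers of $C$. For an effective divisor $\Delta$, the Mahler formula \cite{CT} reads
\begin{equation}\label{eq:mahler}
\ell_C(\Delta)=\hat h(\Delta_C)+\sum_{v\in C}\int\Delta_v\,d\mu_v .
\end{equation}
Here $\Delta_C$ is the induced divisor on the abelian variety over $\Qb(C)$, and $\hat h(\Delta_C)\geq0$ is its canonical height divided by $L^b$. The function $\Delta_v\geq0$ is the local Weil function given by the model. The canonical probability measure $\mu_v$ is Haar measure on the skeleton \cite{Gu2}.

$(i)$ On the abelian variety, the polar divisor of $\partial\varphi$ is at most twice that of $\varphi$. So the first term of \eqref{eq:mahler} vanishes. A dense subset of the skeleton is given by components of special fibres of N\'eron models over finite extensions. Integral invariant derivations are regular on these models and kill a uniformizer. Hence $|\partial\varphi|\leq e^{R_v}|\varphi|$ on the skeleton, and the other terms vanish too.

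$(ii)$ The image $\bar D\subset\bar A$ is a divisor with finite stabilizer. So $\bar D-\bar D$ generates $\bar A$, and $\bar D^\circ$ is dense and open. Suppose that, over $\overline{\Qb(C)}$, the points with $\hat h<c_1\deg_C\omega_{\bar A}$ were dense in $\bar D$. Choose finitely many of them in $\bar D^\circ$ which lie in no proper closed subset of degree less than $c_2$. Specialize them at a point of large height on a cover of $C$. Divided by the height of this point, their N\'eron--Tate heights tend to the geometric ones \cite{Si}, and the Faltings height tends to $\deg_C\omega_{\bar A}$ \cite[Chapter~V]{FC}. This contradicts (R3).

So the essential minimum of $\bar D$, and hence that of $D$, is $\gg\deg_C\omega_{\bar A}$. Zhang's inequality over function fields \cite[\S4]{Gu1} bounds the essential minimum by a constant times $\hat h(D)$. Thus \eqref{eq:mahler} gives $\ell_C(\Delta)\gg\deg_C\omega_{\bar A}$.

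$(iii)$ Put $\Delta:=(\log|\psi|-\Theta)^+$, and let $d$ be the degree of $\psi$ on $E$. The skeleton at $v$ is a circle of length $l_v\geq0$, with $\sum l_v=12\deg_C\omega_E$. For $Q\neq0$ let $i_v(Q)\geq0$ be its intersection multiplicity with the zero section.

Let $\xi_v$ be the point of the skeleton bounding the residue disc of $P$, and let $z_v$ be an integral parameter of that disc centred at $P$. Multiply $\psi$ by $z_v^p$ and by $z_v-z_v(P')$ for each other pole $P'$ in the disc, counted with multiplicity. The maximum principle gives
\[
\log|\kappa|_v+p\Omega_v\leq\log|\psi(\xi_v)|+\sum_{P'\neq P}i_v(P'-P).
\]
The function $\log|\psi|$ is $d$-Lipschitz on the skeleton. Averaging over an arc of measure $\epsilon$ about $\xi_v$ gives
\[
\Delta_v(\xi_v)\leq\epsilon^{-1}\int\Delta_v\,d\mu_v+d\epsilon\,l_v .
\]

To bound $i_v(Q)$ we follow \cite{HS}. It vanishes if $Q$ is torsion. Otherwise $i_v(mQ)\geq i_v(Q)$ and
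\[
\hat h(mQ)=\sum_v\Bigl(i_v(mQ)+\tfrac12l_v\mathbf B_2(m\theta_v)\Bigr),
\]
where $\theta_v\in\mathbb R/\bZ$ and $\mathbf B_2$ is the periodic Bernoulli function. Positivity of the Fej\'er kernel gives $\sum_{m=1}^M(1-\frac m{M+1})\mathbf B_2(m\theta)\geq-\frac1{12}$. Therefore
\[
\frac M2\sum_vi_v(Q)\leq M^3\hat h(Q)+\frac12\deg_C\omega_E .
\]
Both $P$ and $P'$ lie in $\Delta_C$, so $\hat h(P'-P)\ll\hat h(\Delta_C)$. Take $M\geq1/\epsilon$ and sum over $v$. We obtain
\[
\deg_C(\log|\kappa|+p\Omega-\Theta)^+\leq c_\epsilon\,\ell_C(\Delta)+13d\epsilon\deg_C\omega_E .
\]
Transfer this inequality to $\ell$ and let $\epsilon\to0$.
\end{proof}

\subsection{Removing the varying part of the parameter space}

The number $\ell(\omega_A)$ is nonnegative, additive in products and invariant under isogeny. Let $A^+\subseteq A$ be the sum of the simple abelian subvarieties for which it is positive.

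Let $\zeta$ be a vector field on $F$ defined over $k(A)$, and let $R$ be a Cartier divisor on a cover of $T$. We say that $\zeta$ is \emph{bounded by $R$} if
\begin{equation}\label{eq:bdd}
(\log|\zeta\varphi|-2\log^+|\varphi|-R)^+\quad\text{is null}
\end{equation}
for every surjective homomorphism $A'\to A$ and every $\varphi\in k(A'\times F)$ with $\zeta\varphi\neq0$. By \eqref{eq:inv}, the conjugates $(g^{\pm1})^*\zeta$, defined over $k(A\times W)$, are then also bounded by $R$. By \eqref{eq:eta}, \eqref{eq:inv} and Lemma~\ref{lem:three}$(i)$, the field $\eta_\partial$ is bounded by any $R\geq0$ that bounds the poles of $\partial$. Here $\partial$ is lifted to $A'$ through an isogeny splitting, which creates no poles.

\begin{prop}\label{prop:moving}
The family $g$ factors through $W/W^+$.
\end{prop}

\begin{proof}
We may assume $W^+\neq0$. Let $\delta$ be the least positive value of $\ell(\omega_B)$ among the simple factors $B$ of $W$. Consider the triples $(A,\zeta,R)$ in which every simple factor of $A$ is isogenous to one of $W$, and $\zeta\neq0$ is bounded by $R$. Some $\zeta\varphi_l$ is nonzero and $\ell(\log|\zeta\varphi_l|)=0$, so
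\[
\ell(R)\geq-2\max_l\ell(\log^+|\varphi_l|).
\]
We claim that if $\zeta$ is not invariant under translation by $A^+$, there is another triple with $\ell(R')\leq\ell(R)-\delta$.

In that case some $\zeta\varphi_l$, as a function on $A_{k(F)}$, has a geometric polar component $D$ which is not $A^+$-invariant. By \eqref{eq:bdd} and Lemma~\ref{lem:three}$(ii)$, $D$ is a coset $\{\phi(a)=P(x)\}$. Here $\phi\colon A\to\bar A$ is an elliptic quotient with connected kernel, $\ell(\omega_{\bar A})\geq\delta$, and $P$ is an algebraic function of $x\in F$.

We check that $P$ is constant. The bounded field $g^*\zeta$ has a polar component on $A\times W$ which is given near $w=0$ by $\phi(a)=P(g_wx)$. It is not $(A\times W)^+$-invariant, so it is also a coset. Thus $P(g_wx)-P(x)$ is a homomorphism in $w$ near $0$. It vanishes by (L1), and $P$ is constant by (L2).

After an isogeny we may therefore write $A=E\times A_1$, where $\zeta$ has a pole of order $p\geq1$ along $\{P\}\times A_1$ and $P\in E(k)$. The coefficient $\zeta'$ of $z^{-p}$ is a nonzero vector field over $k(A_1)$. If $\varphi$ does not involve the factor $E$, then $\zeta\varphi=(\zeta'\varphi)z^{-p}+\cdots$. Lemma~\ref{lem:three}$(iii)$, with $\Theta=2\log^+|\varphi|+R$, shows that $\zeta'$ is bounded by $R-p\Omega$. This proves the claim.

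Now choose a triple for which $\ell(R)$ exceeds its infimum by less than $\delta$. The conjugate of $\zeta$ by any word with independent generic parameters in $W^M$ is bounded by $R$. By the claim it is invariant under $(W^+)^M$. Let $\fa$ be the span of the $\Lambda$-conjugates of a nonzero specialization of $\zeta$. Specializing the parameters, we find that $g_w^*\zeta_1$ is $W^+$-invariant in $w$ for every $\zeta_1\in\fa$. So $\eta_\partial$ commutes with $\fa$ for $\partial\in\Lie W^+$. By Lemma~\ref{lem:lie}$(ii)$ it vanishes.
\end{proof}

\subsection{The slope inequality}

Replace $W$ by $W/W^+$; this preserves \eqref{eq:per} and \eqref{eq:two}. Now $\ell(\omega_W)=0$. Let $k_0\subseteq k$ be the algebraically closed field of elements of height zero. The moduli point of $W$ is defined over $k_0$, so $W=(W_0)_k$ for an abelian variety $W_0/k_0$. By convention $(1)$, all functions in $k_0(W_0^M)$ have height zero. For $\partial\in\Lie W_0^M$, the field $\eta_\partial$ is bounded by a null divisor.

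\begin{lem}\label{lem:const}
The functions of height zero in $k(W^M\times F)$ are exactly those of $k_0(W_0^M)$.
\end{lem}

\begin{proof}
Let $K_0\subseteq k(F)$ be the field of functions of height zero. Consider a normalized minimal $k$-linear relation among elements of $K_0$. Evaluate it at independent generic points of $F$ and apply Cramer's rule. This expresses its coefficients through functions of height zero on some $F^m$, so they lie in $k_0$. Thus $K_0$ and $k$ are linearly disjoint over $k_0$.

The same argument with independent points of $W^M$ shows that functions of height zero on $W^M\times F$ which are linearly dependent over $k(F)$ are dependent over $K_0$. Let $\psi$ be such a function. Clearing its denominator gives a $k(F)$-linear relation among functions $a_i$ and $\psi a_i$, with $a_i\in k_0(W_0^M)$ linearly independent. Hence $\psi\in K_0(W_0^M)$.

By \eqref{eq:inv}, $g$ now preserves $K_0(W_0)$. If $K_0\neq k_0$, the extension $K_0/k_0$ defines a quotient of our family. Its total space has smaller dimension than $X$, because $K_0$ is a proper, relatively algebraically closed subfield of $k(F)$. By minimality, $K_0=k_0$.
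\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
Consider vector bundles on projective models of the varieties $W^M\times F$, for all $M$, up to pullback. Every subspace of the generic fibre defines a subbundle on a higher model. Put $\deg\cE:=\ell(\det\cE)$, and let $\mu_{\max}(\cE)<\infty$ be the supremum of the slopes of these subbundles. We have
\begin{equation}\label{eq:tensor}
\mu_{\max}(\cE\otimes\cE')\leq\mu_{\max}(\cE)+\mu_{\max}(\cE').
\end{equation}
Indeed, $\ell$ is a movable curve class on each smooth model, and the inequality holds there by \cite[Theorem~4.2]{GKP}.

The supremum is attained. Otherwise, take the largest rank in which it is approached, and pairs of distinct subbundles of that rank whose slopes approach it. Since
\[
\deg(\cE_1+\cE_2)+\deg(\cE_1\cap\cE_2)\geq\deg\cE_1+\deg\cE_2,
\]
their sums approach it in larger rank.

Trivialize $\Lie W$ by a basis defined over $k_0$, with velocity fields $\eta_1,\eta_2,\dots$. Let $\cQ$ be the subbundle of the dual trivial bundle consisting of the linear forms that factor through $\partial\mapsto\eta_\partial(x)$. Every subbundle of a trivial bundle has degree at most zero, with equality only if its Pl\"ucker point has height zero. By Lemma~\ref{lem:const}, a subbundle of $\cQ$ of degree zero would be independent of $x$. This would give a nonzero form factoring through both $T_xF$ and $T_yF$, contrary to \eqref{eq:two}. Hence
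\[
\mu_{\max}(\cQ)=-\mu<0 .
\]

Fix $M$. Choose $e=e_M$ linearly independent velocity fields $\zeta_1,\dots,\zeta_e$ of $g^{(M)}$ coming from $\Lie W_0^M$. In the trivial bundle $\cV^0:=\cO^e$, let $\cV^j$ be the subbundle of those $(c_a)$ for which the field $\sum_ac_a(x)\zeta_a$ vanishes to order at least $j$ at the generic point $x$. By linear independence, $\cV^j=0$ for large $j$. Put $\cN:=\bigoplus_l\varphi_l^*T_{\mathbb P^1}$. Taking the $j$-th derivative gives an injection of generic fibres
\[
\cV^j/\cV^{j+1}\longrightarrow\cQ^{\otimes j}\otimes\cN,\qquad
(c_a)\longmapsto\Bigl(\sum_ac_a\,\eta_{i_1}\cdots\eta_{i_j}\zeta_a\varphi_l\Bigr)_{i_1,\dots,i_j,l}.
\]
Its poles are bounded by a null divisor. Indeed, along any prime divisor one of $\varphi_l$, $1/\varphi_l$ is regular and trivializes the corresponding summand of $\cN$. In that trivialization the map is given by the same formula, applied to this function. Repeated use of \eqref{eq:bdd} bounds the poles of its iterated derivatives there by a fixed null divisor.

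Let $r_j$ be the rank of $\cV^j/\cV^{j+1}$. By \eqref{eq:tensor},
\[
0=\deg\cV^0\leq\sum_jr_j\bigl(\mu_{\max}(\cN)-j\mu\bigr),\qquad r_j\leq Nn^j .
\]
The factor in parentheses is at most $-1$ for all but finitely many $j$. So $e_M=\sum_jr_j$ is bounded independently of $M$. This contradicts Proposition~\ref{prop:alg}.
\end{proof}

\section{Translation orbits on several families of abelian varieties}\label{s:orbits}

\subsection{Reduction to split systems}\label{ss:split}

A translation system is \emph{split} if there is a dominant map $X\dashrightarrow Y$ to a smooth variety, with geometrically irreducible generic fibre, which factors through morphisms $S_i\to Y$, and if $\cB_i=\cC_i\times_YS_i$ for abelian schemes $\cC_i/Y$. Then $\cC_i$ acts on $\cA_i$ over $Y$. Note that shrinking the $S_i$, or replacing the $t_i$ by powers, only enlarges $\fF(\Gamma)$.

Assume (H2), and put $K:=\bC(X)$ and $\kappa:=K^\Gamma$. Then $\kappa=\bigcap_i\bC(S_i)$ is algebraically closed in $K$, so $K':=K\otimes_\kappa\bar\kappa$ is a field.

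\begin{prop}\label{prop:split}
Assume \textup{(H2)} and that $\fF(\Gamma)$ is Zariski dense. Then the system lifts to a split system on a finite cover $\widetilde X\to X$, which satisfies \textup{(H2)} and has dense finite orbits. The field $\bC(Y)$ is finite over $\kappa$, and the function field $\widetilde K$ of the geometric generic fibre of $\widetilde X\dashrightarrow Y$ is Galois over $K'$.
\end{prop}

\begin{proof}
Let $B_i/K$ be the generic fibre of $f_i^*\cB_i$, with the point $\xi_i:=f_i^*\sigma_i$. For a finite set $I\subset\Gamma\times\{1,\dots,r\}$, let $G_I$ be the identity component of the Zariski closure of the group generated by $(\gamma^*\xi_i)_{(\gamma,i)\in I}$. This section is torsion at every point of $\fF(\Gamma)$ in a dense open set. By (R1), $\dim G_I\leq\dim X$.

Choose $I$ containing all $(1,i)$, with $G:=G_I$ of maximal dimension. Each $B_i$ is a quotient of $G$. For $\gamma\in\Gamma$, the projections of $G_{I\cup I\gamma}$ onto $G$ and onto $G_{I\gamma}=\gamma^*G$ are isogenies. So $\gamma^*G$ is $K$-isogenous to $G$.

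On a very general fibre of $f_i$, the vector $\sigma_i$ generates a dense subgroup \cite[Lemma~4.9]{DT}. By (R2), the moduli map of $G$ is constant on that fibre. Hence the moduli point of $G$ is defined over $\kappa$, and $G$ is geometrically isomorphic to an abelian variety $G_0/\bar\kappa$. Let $\widetilde K/K'$ be the finite Galois extension cut out by the Galois action on $\operatorname{Hom}(G_0,G)\otimes\bQ$, with homomorphisms taken over an algebraic closure. It depends only on the isogeny class of $G$. So every $t_i$ extends to $\widetilde K$.

Consider the normalization in $\widetilde K$ of the generic fibre of $f_i$, over $\kappa_i:=\bC(S_i)\otimes_\kappa\bar\kappa$. Its branch locus is $t_i$-invariant, hence empty by (H2). Let $\tilde\kappa_i$ be the algebraic closure of $\kappa_i$ in $\widetilde K$. By the Serre--Lang theorem, the normalization is a torsor under an abelian variety $\widetilde B_i/\tilde\kappa_i$ isogenous to the generic fibre of $\cB_i$. The group $\operatorname{Gal}(\widetilde K/K')$ surjects onto $\operatorname{Gal}(\tilde\kappa_i/\kappa_i)$, so $t_i$ has a lift $\tilde t_i$ fixing $\tilde\kappa_i$. This lift covers a generating translation, and so is itself one.

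Over $\widetilde K$, the variety $\widetilde B_i$ is a quotient of $G_0$. Since $\widetilde K/\tilde\kappa_i$ is regular, the same holds over $\tilde\kappa_i$. So $\widetilde B_i$ is the base change of an abelian variety over $\bar\kappa$. Descend all these data to a finite extension $\bC(Y)$ of $\kappa$, normalize $X$ in the resulting field, and shrink the bases. This gives the split system. Its orbits map into orbits of $\Gamma$ under the finite map $\widetilde X\to X$, so its finite orbits are dense.
\end{proof}

\subsection{Torsion loops}

\begin{prop}\label{prop:commute}
In a split system satisfying \textup{(H2)} and having Zariski-dense finite orbits, the birational actions of the $\cC_i$ commute.
\end{prop}

We begin with some reductions. After a finite base change, all geometric endomorphisms of the generic fibre of $\cC:=\prod_i\cC_i$ are defined over $Y$. Spread the data out over a finitely generated $\Qb$-subalgebra of $\bC$, and regard the total spaces as $\Qb$-varieties. The points whose orbit has at most a given size form a constructible set defined over $\Qb$. The union of these sets is dense in the original complex fibre, and hence in the total space. We may therefore assume that everything is defined over $\Qb$, and that $\fF(\Gamma)\cap X(\Qb)$ is dense.

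Write $\sigma:=(\sigma_i\circ f_i)_i\colon X^\circ\to\cC$, and let $e_i\in\End\cC$ be the projector onto $\cC_i$. Rational maps between abelian varieties are affine, and homomorphisms are rigid. So there is $u\in\End\cC$, with $e_iue_i=0$, such that
\begin{equation}\label{eq:u}
\sigma(c\cdot x)=\sigma(x)+u(c)\qquad(c\in\cC_i,\ \ x,\,c\cdot x\in X^\circ).
\end{equation}

Fix $L\geq2$, and let $i(j)\in\{1,\dots,r\}$ be the residue of $j$ modulo $r$. A point of $\cC^L$ is a word $w=(w_1,\dots,w_{rL})$ with $w_j\in\cC_{i(j)}$. Let $g_w$ be the map that applies these letters in order, and put
\[
W:=\ker\bigl(\text{sum}\colon\cC^L\to\cC\bigr)\simeq\cC^{L-1}.
\]
This abelian scheme is the sum of the subschemes $W_j$ of words with $c$ in position $j$, $-c$ in position $j+r$, and zero elsewhere. Along each $W_j$ we have $g_w=\mathrm{id}$. By \eqref{eq:u}, $\sigma\circ g_w=\sigma$ for $w\in W$.

For $\bn\in\bZ^{rL}$ and $a\in\cC$, define the word $w=P(\bn)a$ recursively by
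\[
w_j=n_j\,e_{i(j)}\bigl(a+u(w_1+\dots+w_{j-1})\bigr).
\]
Thus $P$ is a polynomial in $\bn$ with coefficients in $\operatorname{Hom}(\cC,\cC^L)$. If $\sigma(x)=a$ and all intermediate points lie in $X^\circ$, then \eqref{eq:u} gives
\begin{equation}\label{eq:word}
g_{P(\bn)a}(x)=t_{i(rL)}^{n_{rL}}\cdots t_{i(1)}^{n_1}(x).
\end{equation}
The next lemma says that, when $a$ is torsion, many of these words close up.

\begin{lem}\label{lem:loops}
For a suitable $L$, the following holds. Let $(x_\nu)$ be a generic sequence in $X^\circ$, lying above $(y_\nu)$, with $a_\nu:=\sigma(x_\nu)$ torsion. Then the sets $\Omega_\nu:=W_{y_\nu}\cap P(\bZ^{rL})a_\nu$ carry diffuse measures.
\end{lem}

\begin{proof}
Define $N_i\in\End(\cC^2)$ by $N_i(a,d):=(0,e_i(a+ud))$, so that $N_i^2=0$. Let $\mathbf G$ be the connected algebraic $\bQ$-group generated by the subgroups $1+\bG_aN_i$, and put
\[
\Phi\colon\mathbb A^{rL}\to\mathbf G,\qquad\Phi(\bn):=(1+n_{rL}N_{i(rL)})\cdots(1+n_1N_{i(1)}).
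\]
The second coordinate of $\Phi(\bn)(a,0)$ is the sum of the letters of $P(\bn)a$. Since $a_\nu$ is torsion, it follows that
\begin{equation}\label{eq:prof}
P(\bn)a_\nu\in\Omega_\nu\qquad\text{whenever }\bn\in\widehat\bZ^{rL}\text{ and }\Phi(\bn)=1 .
\end{equation}

For long words $\Phi$ is dominant, and hence submersive at some integral point. Follow this word by its inverse, padding with zeros. We get an integral word $\rho$ of some length $rL_1$ at which $\Phi$ is submersive, and such that $\Phi(s\rho)=1$ for all scalars $s$. Take $L:=2L_1+1$. Then $\Phi^{-1}(1)$ is smooth at $\rho_1:=(\rho,0,0)$ and $\rho_2:=(0,0,\rho)$, and contains the plane they span. Let $\cN$ be its unique geometric component through these two points. It is defined over $\bQ$ and contains $0$.

Let $\mathbf d_j$ have entries $1$ and $-1$ in positions $j$ and $j+r$, and zero elsewhere. The interval $[j,j+r]$ misses the block occupied by one of $\rho_1,\rho_2$. The plane spanned by that point and $\mathbf d_j$ lies in $\Phi^{-1}(1)$, hence in $\cN$. So $\mathbf d_j\in\cN$. Note that $P(\mathbf d_j)a$ is the word of $W_j$ with $c=e_{i(j)}a$.

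By convention $(2)$, it suffices to rule out that, along a subsequence, $\Omega_\nu$ lies in a proper hypersurface section of $W_{y_\nu}$ of fixed degree. Suppose it does, and let $b$ be the relative dimension of $W$. Then the sets $\Omega_\nu^M$ lie in a constructible subset of the fibre power $W^M$ of dimension at most $c+M(b-1)$, with $c$ independent of $M$. Take $M>c$, and apply (R1) to the components of the closure of the torsion points of this subset. We obtain finitely many nonzero homomorphisms $\phi\colon W^M\to\cC$ such that, for large $\nu$, each point of $\Omega_\nu^M$ is killed by one of them.

Put $\cV:=\cN^M$. After replacing each $\phi$ by a multiple, we can write on $\cV$
\[
\phi\bigl(P(\bn_1)a,\dots,P(\bn_M)a\bigr)=\sum_{s=1}^{d_\phi}p_s(\bn_1,\dots,\bn_M)\,\psi_s(a).
\]
Here $\psi_s\in\End\cC$, and the $p_s$ are integer polynomials that are linearly independent on $\cV$. For each $\phi$, some section $\psi_s\circ\sigma$ is non-torsion. Indeed, $\phi$ is nonzero on some $W_j$ in some factor. Put $\mathbf d_j$ in that factor and $0$ in the others, and use (H2).

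Let $R:=\sum_\phi d_\phi$. Let $Q$ be the polynomial on $\cV^R$ that is the product, over all $\phi$ and all choices of $d_\phi$ of the $R$ points, of the determinant of the values of the $p_s$ at those points. It is not identically zero. By Lang--Weil and Hensel's lemma, $\cV^R$ has a $\bZ_p$-point where $Q$ is a unit, for almost all $p$. For the other $p$ there is a $\bZ_p$-point with $Q\neq0$ near a smooth integral point. So there is a point of $\cV^R(\widehat\bZ)$ at which $Q$ divides a nonzero integer $m$.

By \eqref{eq:prof}, this point gives $R$ elements of $\Omega_\nu^M$. Some $\phi$ kills at least $d_\phi$ of them. By Cramer's rule, $m\psi_s(a_\nu)=0$ for all the corresponding $s$. Thus the $x_\nu$ lie in a fixed proper closed subset, which contradicts genericity.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:commute}]
The scheme $W$ contains all commutator words. So if the actions do not commute, $g$ is not the identity on $W\times_YX$. Let $X\dashrightarrow T$ be given by the field of $g$-invariant functions. Since $W$ has connected fibres, this field is algebraically closed in $\Qb(X)$. The geometric generic fibre $F$ is therefore irreducible of positive dimension, and carries no nonconstant invariant function. Both $X\dashrightarrow Y$ and $\sigma$ factor through $T$. Pull $W$ back to $T$. By Lemma~\ref{lem:orbit}, some $g^{(M)}$ is a loop family; the subschemes $W_j$ give (L1).

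Let $X_1\subseteq X^\circ$ be a sufficiently small dense open set. Choose a generic sequence $x_\nu\in X_1(\Qb)$ of points with finite orbit, with images $\tau_\nu\in T$. Put
\[
O_\nu:=\Gamma(x_\nu)\cap(X_1)_{\tau_\nu}.
\]
The map $\sigma$ takes a constant torsion value $a_\nu$ on $(X_1)_{\tau_\nu}$. Let $\lambda_\nu$ be given by Lemma~\ref{lem:loops}. For $x\in O_\nu$, consider the $w$ for which $g_w^{\pm1}$ can be evaluated at $x$ letter by letter inside $X_1$. They form an open set which contains $0$ and whose complement has bounded degree. Its $\lambda_\nu$-measure tends to $1$ uniformly in $x$. For such $w\in\Omega_\nu$, \eqref{eq:word} gives $g_w^{\pm1}x\in O_\nu$. Hence \eqref{eq:per} holds for $g$, and so for $g^{(M)}$. This contradicts Theorem~\ref{thm:D}.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
$(i)\Rightarrow(ii)$. The section $\xi$ is torsion on $\fF(\Gamma)\cap X^\circ$, so the rank condition follows from (R1). Pass to the split system of Proposition~\ref{prop:split}. By Proposition~\ref{prop:commute}, the abelian variety $\cC_{\bar\kappa}$ acts birationally on the geometric generic fibre of $\widetilde X\dashrightarrow Y$.

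A function invariant under this action is fixed by all the $\tilde t_i$. Its minimal polynomial over $K'$ then has coefficients in $(K')^\Gamma=\bar\kappa$, so the function is constant. By the theorems of Weil and Rosenlicht, the action has a dense orbit. The fibre is therefore equivariantly birational to a quotient $J$ of $\cC_{\bar\kappa}$. Each $\cC_i$ acts generically freely, and so embeds in $J$. Spreading out over a finite cover of an open subset of $Y$ gives $\cJ$, $\cJ_i$, $\tilde\sigma_i$ and $q$.

$(ii)\Rightarrow(i)$. Let $\widetilde\Gamma$ be generated by the automorphisms $\tilde t_i(x):=x+\tilde\sigma_i(x)$ of $\cJ$. If $q$ is defined at $x$ and $q(x)\in\cA_i$, then $q=t_i^{\pm1}\circ q\circ\tilde t_i^{\mp1}$ is defined at $\tilde t_i^{\pm1}x$, with value $t_i^{\pm1}q(x)$. Hence
\begin{equation}\label{eq:down}
\#\Gamma(q(x))\leq\#\widetilde\Gamma x\qquad\text{whenever $q$ is defined at $x$.}
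\end{equation}
By (R1), the torsion values of $\xi$ are dense. On a general coset of $\cJ_i$, the map $q$ is an isogeny of torsors. So the points $x\in\cJ$ at which all $\tilde\sigma_i(x)$ are torsion are dense. Let $x$ be such a point, above $y\in Y$, and let $m$ kill all the $\tilde\sigma_i(x)$. The maps $\tilde\sigma_i$ are affine on $\cJ_y$, so $x+\cJ_y[m]$ is $\widetilde\Gamma$-invariant. Now apply \eqref{eq:down}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
If $\fF(\Gamma)$ is dense, the preceding proof with $\kappa=\bC$ identifies the Galois extension $\widetilde K/K$ with $\bC(J)/\bC(X)$. Birational self-maps of $J$ are affine automorphisms, so $X$ is birational to $J/\operatorname{Gal}(\widetilde K/K)$. The same proof shows that $\widetilde\Gamma$ has finite orbits. Conversely, if a group of affine automorphisms of $J$ has a finite orbit through $x$, then every point of $x+J_{\rm tor}$ has finite orbit. We conclude by \eqref{eq:down}, whose proof applies to any lifts.
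\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
The closure $E_i$ of $\fF(\Gamma)\cap\cA_i$ in $\cA_i$ is $t_i$-invariant.

$(i)$ The set $Z\cap\cA_i$ is a component of $E_i$, so it is preserved by a power of $t_i$. Over the generic point of $f_i(Z\cap\cA_i)$, let $\cB_i'$ be the identity component of the closure of $\bZ\sigma_i$. Choose $m$ such that, for all $i$, the map $t_i^m$ preserves $Z$ and $m\sigma_i$ lies in $\cB_i'$. Then $Z$ is invariant under $\cB_i'$, and a dense open subset of $Z$ is a torsor over its quotient by $\cB_i'$. We obtain a translation system on $Z$ which satisfies (H2) and has dense finite orbits. Theorem~\ref{thm:A} applies to it.

$(ii)$ By Theorem~\ref{thm:A}, $E_i\neq\cA_i$. By (H2) it misses the generic fibre of the proper map $f_i$. Take $Z_i:=f_i(E_i)$.
\end{proof}

\subsection{Torsion conditions and isotriviality do not decide density}

\begin{expl}\label{ex:skew}
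Let $E$ be an elliptic curve and $F$ any projective variety. Let $\psi(a,b,z)=(a,b,\psi_{a,b}z)$ be a birational self-map of $X:=E\times E\times F$. Put
\[
t_1(a,b,z):=(a,a+b,z),\qquad s(a,b,z):=(a+b,b,z),\qquad t_2:=\psi s\psi^{-1}.
\]
This is a split system over a point. It satisfies (H2), and (H1) fails when $\dim F>0$. Above $E[m]\times E[m]$, both translation vectors are killed by $m$. So every torsion condition holds along the whole orbit of such a point, and the ordered words $t_1^nt_2^{n'}$ have finite orbits on a dense set.

The two actions of $E$ commute exactly when $\psi_{a+c,b}\psi_{a,b}^{-1}$ is independent of $b$, that is, when
\[
\psi_{a,b}=\psi'_a\circ\psi''_b
\]
for families $\psi'$ and $\psi''$. In that case $\psi'$ conjugates $(t_1,s)$ to $(t_1,t_2)$, and $\fF(\Gamma)$ is dense. In every other case, Proposition~\ref{prop:commute} shows that $\fF(\Gamma)$ is not Zariski dense.
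\end{expl}

\begin{expl}
Let $\cE/Y$ be a non-isotrivial elliptic scheme. On $\cE\times_Y\cE$, take $t_1(a,b)=(a,a+b)$ and $t_2(a,b)=(a+b,b)$. Both fibrations are non-isotrivial and (H2) holds, yet every torsion point has finite orbit. So without (H1) non-isotriviality does not confine finite orbits, and non-constant abelian schemes are needed in the definition of Kummer type.
\end{expl}

\end{document}
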